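\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\TT{\mathbb{T}}\def\RR{\mathbb{R}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\p{\partial}
\def\cC{\mathcal{C}}\def\cD{\mathcal{D}}\def\cJ{\mathcal{J}}
\newcommand{\W}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The zeroth law of turbulence for all Leray--Hopf solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zeroth law of turbulence predicts that a forced three-dimensional flow dissipates energy at a positive mean rate in the limit of vanishing viscosity, however the flow was started. Cheskidov (2023) found special solutions with this property, driven by viscosity-dependent forces, and asked whether such an anomaly can survive ensemble averaging. We prove that it can. We construct one time-dependent force, independent of the viscosity and uniformly continuous in every $L^p$, $p<\infty$, and a sequence of viscosities tending to zero for which a single strong solution attracts all Leray--Hopf solutions exponentially. Along this sequence, the mean energy and the mean dissipation of every solution converge to the same two positive constants. The main ingredient is a stabilization theorem without feedback. Repetitions of any smooth motion from rest to rest become globally attracting when they are interrupted, for an arbitrarily small fraction of time, by suitable pauses with a force of size $\nu^2$.
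\end{abstract}

\maketitle

\section{Introduction}

Kolmogorov's theory \cite{Kol41} rests on the hypothesis, called the dissipation anomaly or the zeroth law of turbulence, that
\begin{equation}\label{eq:law}
\frac{\epsilon\ell}{U^3}\to c>0\qquad\text{as}\qquad Re=\frac{U\ell}{\nu}\to\infty .
\end{equation}
Here $\epsilon$ is the mean dissipation rate, $U$ is the root mean square velocity, $\ell$ is the size of the flow, and $\nu$ is the viscosity. The hypothesis concerns the statistical steady state, so it should not depend on the initial data. For steady forces, Doering and Foias \cite{DF02} proved the corresponding upper bound for every Leray--Hopf solution. A lower bound for every solution requires excluding all laminar states and bounding the energy of all solutions independently of $\nu$.

Cheskidov \cite[Theorem 1.3]{Che23} constructed time-periodic solutions satisfying \eqref{eq:law}, with viscosity-dependent forces converging in $C(\RR;L^2)$. Each of them is one trajectory on a possibly huge attractor, and may be unstable. Finding an anomaly that persists under ensemble averaging, and would therefore be seen in a long run from arbitrary data, is posed as an open problem in \cite[Section 1.2]{Che23}. We solve this problem, with a force that does not depend on the viscosity.

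\subsection{Dissipation anomaly for all solutions}
We study the equations
\begin{equation}\label{NSE}\tag{NSE}
\p_tu+(u\cdot\nabla)u=-\nabla p+\nu\Delta u+f,\qquad \nabla\cdot u=0,
\end{equation}
on $\TT^3=(\RR/2\pi\ZZ)^3$ with normalized measure, so $\ell=2\pi$. Velocities and forces belong to the space $H$ of real, divergence-free, mean-zero $L^2$ fields, whose norm is denoted by $\|\cdot\|$. A Leray--Hopf solution satisfies the energy inequality starting from its initial time, if it has one, and from almost every other time. It is \emph{complete} if it is defined for all $t\in\RR$. With $\langle\cdot\rangle$ denoting any generalized (Banach) limit of time averages over $[0,T]$ as $T\to\infty$, we set
\[
\epsilon=\langle\nu\|\nabla u\|^2\rangle,\qquad U^2=\langle\|u\|^2\rangle .
\]

\noindent{\bf Questions:}
\begin{enumerate}
\item Can a solution with dissipation anomaly for long time averages be stable?
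\item Can \eqref{eq:law} hold for every solution, and hence for every ensemble?
\item Can this happen for a force independent of the viscosity?
\end{enumerate}
All three answers are positive.

\begin{definition}\label{def:attract}
A complete solution $u_*\in C_b(\RR;H^1)$ \emph{attracts all solutions} if there is $\beta>0$, and for every $R$ a time $T_R$, such that each Leray--Hopf solution on $[t_0,\infty)$ with $\|u(t_0)\|\le R$ satisfies
\[
\|u(t)-u_*(t)\|_{H^1}\le e^{-\beta(t-t_0)},\qquad t\ge t_0+T_R .
\]
\end{definition}

In this case $u_*$ is the only complete Leray--Hopf solution bounded in $H$. Thus the weak pullback attractor \cite{CK15} is the single trajectory $u_*$.

\begin{theorem}\label{thm:main}
There are a force $f:\RR\to H$, constants $\epsilon_0,U_0,C>0$, and viscosities $\nu_j\to0$ with the following properties.
\begin{enumerate}
\item For every $p<\infty$, the force is uniformly continuous in $L^p$ and has relatively compact range in $L^p$.
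\item For $\nu=\nu_j$, \eqref{NSE} has a complete solution $u^{\nu_j}$ that attracts all solutions, and $\sup_t\|u^{\nu_j}(t)\|\le C$.
\item For $\nu=\nu_j$, every Leray--Hopf solution, and every generalized limit,
\[
|\epsilon-\epsilon_0|+|U^2-U_0^2|\le C\,8^{-j}.
\]
\end{enumerate}
In particular, $Re\to\infty$ and $\epsilon\ell/U^3\to2\pi\epsilon_0/U_0^3>0$ as $j\to\infty$, uniformly over all Leray--Hopf solutions.
\end{theorem}

Since the attraction is uniform, the same conclusion holds after averaging over any ensemble of solutions with bounded initial energy.

\begin{remark}[Energy cascade]
The dissipated energy is injected at large scales. Let $P_{\le\kappa}$ be the Fourier cutoff, and let $\Pi_\kappa=\langle((u\cdot\nabla)u,P_{\le\kappa}u)\rangle$ be the mean flux through the wavenumber $\kappa$. Every solution is eventually strong, so $\epsilon=\langle(f,u)\rangle$. The energy balance for $P_{\le\kappa}u$ then gives
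\[
|\Pi_\kappa-\epsilon|\le U\sup_t\|f-P_{\le\kappa}f\|+\nu_j\kappa^2U^2 .
\]
By compactness of the range of $f$, every solution has flux $\epsilon_0+o(1)$ throughout the range $1\ll\kappa\ll\nu_j^{-1/2}$.
\end{remark}

\begin{remark}[Periodic forces]\label{rem:periodic}
The proof also yields smooth time-periodic forces, converging to $f$ in $L^p$ locally uniformly in time, for which a smooth periodic solution attracts all solutions and (3) holds.
\end{remark}

\begin{remark}[Limitations]
The force is specially designed and depends on time. It nearly vanishes on long time intervals of small density, and we claim no H\"older regularity for it. The viscosities form a sparse sequence. For each $j$ the attraction persists under small perturbations of the force, but neither their allowed size nor the rate $\beta$ is claimed to be uniform in $j$.
\end{remark}

\subsection{Previous results}

\subsubsection{Dissipation anomaly}
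On a finite time interval, the first example for the forced equations is due to Bru\`e and De Lellis \cite{BDL23}. They used $2+\frac12$ dimensional flows, in which a planar velocity mixes the third component. Later examples approach the Onsager regularity \cite{BCCDS,CP25} or have time-independent forces \cite{JS24}. Stability under geometric perturbations of such a construction is studied in \cite{Li26}. These works, like \cite{Che23}, treat particular solutions. The law \eqref{eq:law} for all solutions is known for the dyadic model \cite{CF09}. We know of no earlier result of this kind for \eqref{NSE}.

\subsubsection{Stabilization}
Unstable flows can be stabilized by feedback \cite{BRS11}, but a feedback force depends on the solution. Rapidly oscillating forces produce globally attracting solutions because their effect averages out \cite{CMTZ}. Here the force must be prescribed in advance, and the attracting solution must have a large Reynolds number.

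We lower Lyapunov exponents by exchanging Oseledets directions, as in the method of Ma\~n\'e, Bochi, and Viana \cite{BV05}; see also \cite{BC08,BM15}. In those works the linear cocycle can be perturbed freely. We may only use linearizations of \eqref{NSE}, and Theorem~\ref{thm:swap} shows that they suffice. In its proof, linearizing around a small nonzero loop follows Coron's return method \cite{Cor07}. A related use of bounded flows to cross spectral gaps, for passive scalars, appears in \cite{Row25}.

\subsubsection{Other tools}
We use enhanced dissipation by a shear flow \cite{BCZ17,Wei21,ABN22} and the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS17}. Imitating a low-frequency force by a high-frequency one goes back to \cite{Shn97,AS05}. Our dissipating blocks are $2+\frac12$ dimensional as in \cite{BDL23}, and they use mixing followed by unmixing as in \cite{Che23}.

\section{Main results}

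Here we state the stabilization results behind Theorem~\ref{thm:main}. Let $\PP$ be the orthogonal projection onto $H$, and write
\[
B(u,v)=\PP(u\cdot\nabla v),\qquad F_\nu[u]=\p_tu+B(u,u)-\nu\Delta u,\qquad |g|_*=\sup_t\|g(t)\|_{H^{-1/2}} .
\]
Thus $u$ solves \eqref{NSE} with force $F_\nu[u]$, and the Euler equations with force $F_0[u]$.

A \emph{loop} of length $T$ is a smooth field on $\TT^3\times[0,T]$, with values in $H$, that vanishes for $t$ near $0$ and $T$. We write $u*w$ for $u$ followed by $w$, and $u^n$ for $n$ consecutive copies of $u$. An \emph{arrangement} of $u$ is a field on $\TT^3\times\RR$ that equals time translates of $u$ on some non-overlapping intervals and vanishes elsewhere. The periodic extension is an example. For $\nu>0$, let $L_u$ be the solution operator from time $0$ to time $T$ of
\begin{equation}\label{eq:lin}
\p_ty=\nu\Delta y-B(u,y)-B(y,u).
\end{equation}
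It maps $H$ boundedly into $H^1$, so it is compact on $H$. Moreover, $L_{u*w}=L_wL_u$.

\begin{definition}
Fix $m\ge1$ and $0<\nu\le1$. A \emph{control} is a loop $w$ that vanishes within time $1$ of its endpoints and satisfies the space-time bounds
\[
\|w\|_{C^m}\le C_m\nu,\qquad \|F_\nu[w]\|_{C^m}\le C_m\nu^2 .
\]
The constant $C_m$ depends only on $m$ and is fixed in Section~\ref{sec:swap}. A loop is \emph{built from} $u$ if it is a concatenation of copies of $u$ and controls, beginning and ending with $u$. Its \emph{idle fraction} is the supremum over $t$ of the proportion of $[0,t]$ occupied by the controls.
\end{definition}

\begin{theorem}[Stabilization without feedback]\label{thm:stab}
For every loop $u$ and every $\eta>0$ there are a loop $\tilde u$ built from $u$, with idle fraction at most $\eta$, and constants $\delta,K>0$ with the following property. Let $\bar u$ be an arrangement of $\tilde u$, and let $f\in L^\infty(\RR;H)$ satisfy $|f-F_\nu[\bar u]|_*\le\delta$. Then \eqref{NSE} has a solution $u_*$ that attracts all solutions, and
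\[
\sup_t\|u_*(t)-\bar u(t)\|_{H^1}\le K\,|f-F_\nu[\bar u]|_* .
\]
In particular, the periodic extension of $\tilde u$ attracts all solutions driven by its own force.
\end{theorem}

No smallness or stability of $u$ is assumed. The proof rests on a statement about the exterior powers $\W pH$. Recall that a $p$-vector is \emph{decomposable} if it has the form $y_1\wedge\dots\wedge y_p$.

\begin{theorem}\label{thm:swap}
For every $p\ge1$ and all decomposable $e,\varphi\in\W pH$ there is a control $w$ such that
\[
(\W pL_w\,e,\varphi)=0 .
\]
\end{theorem}

Equivalently, given two $p$-dimensional subspaces, some control sends a nonzero vector of the first into the orthogonal complement of the second. The size of the control does not depend on $p$ or on the subspaces.

Theorem~\ref{thm:main} is proved by induction. At stage $j$ we have an Euler flow that repeatedly sends energy to a high frequency. We pick a small $\nu_j$, change the force slightly so that this energy is dissipated, and stabilize the resulting viscous flow. These changes destroy the Euler flow. We restore it by a force of such high frequency that the flows with viscosities $\nu_1,\dots,\nu_j$ barely notice it.

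\medskip\noindent{\bf Open questions.} Can the force in Theorem~\ref{thm:main} be smooth, or independent of time? Can the conclusion hold for all small viscosities?

\section{The linearized equations: proof of Theorem~\ref{thm:swap}}\label{sec:swap}

We will use the following enhanced dissipation estimate twice. It is \cite[Theorem 1.1]{ABN22} for the profile $\sin s$, after rescaling time; see also \cite{BCZ17,Wei21}.

\begin{lemma}\label{l:ED}
There are $Q_0,C_0,c_0>0$ such that for $Q\ge Q_0$ every solution of $\p_t\zeta+iQ\sin(s)\zeta=\p_s^2\zeta$ on $\TT$ satisfies
\[
\|\zeta(t)\|_{L^2}\le C_0e^{-c_0\sqrt Q\,t}\|\zeta(0)\|_{L^2}.
\]
\end{lemma}

In the rest of this section $\nu=1$. A loop is \emph{admissible} if $\|w\|_{C^{m+2}}\le A_*$, where $A_*=A_*(m)\ge1$ is given by Lemma~\ref{l:kolm} below. Concatenations of admissible loops are admissible. It suffices to prove Theorem~\ref{thm:swap} with an admissible loop in place of a control. Indeed, apply that statement to $\W pe^{\Delta}e$ and $\W pe^{\Delta}\varphi$, and add a unit interval of rest at each end of the loop. Then replace $w$ by $\nu w(x,\nu t)$. This preserves $L_w$ and multiplies the force by $\nu^2$, and it determines $C_m$.

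Let $H_K\subset H$ be the span of the Fourier modes with $0<|k|\le K$, and let $P_K$ be the projection onto it. Note that $\dim H_1=12$.

\begin{lemma}\label{l:onto}
For every integer $K\ge1$, the set $\{P_KL_wP_K: w\text{ admissible}\}$ contains a neighborhood in $\End(H_K)$ of an operator $G$ that commutes with $\Delta$ and is a positive multiple of the identity on $H_1$.
\end{lemma}

\begin{proof}
Choose orthogonal unit vectors $\xi,a$ with $\xi\cdot k\ne0$ and $a\cdot k\neq0$ for all $k\in\ZZ^3\setminus\{0\}$. Any $\xi$ with rationally independent coordinates will do, and then only countably many $a$ are excluded. Fix an integer $N>4K$. Let $q\in N\ZZ^3$ tend to infinity with $q/|q|\to\xi$, and let $a_q\perp q$ tend to $a$. Let $\Gamma$ be the group of signed permutation matrices, and fix a nonzero $\chi\ge0$ in $C_c^\infty(0,1)$. Consider the loop of length $2$
\[
w_0=\sigma\chi(t)\sum_{\gamma\in\Gamma}\gamma a_q\sin(\gamma q\cdot x),\qquad G=P_KL_{w_0}P_K .
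\]
We first take $q$ large and then $\sigma>0$ small, so that $\|w_0\|_{C^{m+2}}<1$. For large $q$ the vectors $\gamma q$ are distinct.

\step{Symmetry.}
The propagator of $w_0$ sends the frequency $k$ into $k+N\ZZ^3$. Hence $G$ preserves each frequency and commutes with $\Delta$. It also commutes with the action $y\mapsto\gamma y(\gamma^{-1}x)$ of $\Gamma$. The stabilizer of $e_1$ acts irreducibly on $\mathbb Ce_2+\mathbb Ce_3$, and $\Gamma$ is transitive on the six frequencies of length $1$. So $G$ is a scalar on $H_1$. This scalar is real, and it is close to $e^{-2}$ for small $\sigma$.

\step{The differential.}
By the inverse function theorem, applied on a finite-dimensional space of variations, it remains to show that the differential of $w\mapsto P_KL_wP_K$ at $w_0$ is onto. We may complexify. Let $\PP_k$ be the projection onto $k^\perp$. For divergence-free $h=be^{ir\cdot x}$ and $y=ce^{il\cdot x}$,
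\begin{equation}\label{eq:symbol}
B(h,y)+B(y,h)=i\,\PP_{l+r}\big[(b\cdot(l+r))\,c+(c\cdot(l+r))\,b\big]e^{i(l+r)\cdot x}.
\end{equation}
Let $S$ be the propagator of $w_0$ from time $0$ to time $1$. For $c\perp k$, let $S_kc$ be the Fourier coefficient of $S(ce^{ik\cdot x})$ at $k+q$. The terms $\gamma=\pm\mathrm{Id}$ give $w_0$ the coefficient $-i\sigma\chi a_q$ at $q$. So Duhamel's formula yields
\begin{equation}\label{eq:sat}
S_kc=-\sigma\alpha_k\PP_{k+q}\big[(a_q\cdot k)c+(c\cdot q)a_q\big]+O(\sigma^2),\qquad
\alpha_k=\int_0^1\chi(t)e^{-(1-t)|k+q|^2-t|k|^2}dt>0 .
\end{equation}

Take the variation $h=\psi(t)be^{i(d-q)\cdot x}$, where $\psi\in C_c^\infty(1,2)$, $d\in\ZZ^3$, $|d|\le2K$, and $b\perp d-q$. Among the frequencies $k+N\ZZ^3$ with $|k|\le K$, only $k+q$ can be returned by $h$ to the ball of radius $K$. Therefore the differential in the direction $h$ sends each frequency $k$ to $k'=k+d$. By \eqref{eq:symbol}, it acts there as
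\begin{equation}\label{eq:block}
c\mapsto\PP_{k'}\big[(b\cdot k')S_kc+(S_kc\cdot k')b\big]
\end{equation}
multiplied by $-i\int\psi(t)e^{-(2-t)|k+d|^2-(t-1)|k+q|^2}dt$. For large $q$, the exponents $|k+d|^2-|k+q|^2$ are distinct for distinct $k$ in the ball, because $\xi$ is orthogonal to no nonzero lattice vector. So $\psi$ can be chosen to make this integral nonzero for exactly one prescribed $k$. Hence the range of the differential contains the block \eqref{eq:block} for each pair $k,k'$ separately.

Divide \eqref{eq:block} by $-\sigma\alpha_k|q|$, and let $\sigma\to0$ and then $q\to\infty$. By \eqref{eq:sat}, the limiting blocks are
\[
c\mapsto(c\cdot\xi)\,\PP_{k'}\big[(b\cdot k')a+(a\cdot k')b\big],\qquad b\perp\xi .
\]
Since $a\cdot k'\ne0$, the bracket runs over all of $\xi^\perp$. Since $\xi\cdot k'\neq0$, the map $\PP_{k'}$ sends $\xi^\perp$ onto $k'^\perp$. The same argument applies with $\gamma q$ in place of $q$, and the vectors $\gamma\xi$ span $\RR^3$. So the limiting blocks span all linear maps $k^\perp\to k'^\perp$. Spanning is an open condition and there are finitely many pairs $k,k'$, so the differential is onto.
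\end{proof}

The next lemma shows that a shear of fixed amplitude can reverse the order of decay rates across any part of the Stokes spectrum.

\begin{lemma}\label{l:kolm}
There is $A_*$, depending only on $m$, with the following property. For every integer $n\ge1$ there are an admissible loop with propagator $D$, a $D$-invariant subspace $X$, and eigenfunctions $y_-\in X$ and $y_+$ of $-\Delta$, with eigenvalues at most $n$ and greater than $n+1$ respectively, such that
\[
Dy_+=\mu y_+,\qquad \|D|_X\|<\mu .
\]
Moreover, $D$ has infinitely many nonzero eigenvalues.
\end{lemma}

\begin{proof}
Put $\kappa_1=\lfloor\sqrt n\rfloor$, $\kappa_3=\lfloor\sqrt{n-\kappa_1^2}\rfloor$, $\kappa=(\kappa_1,0,\kappa_3)$, and $l=(0,\kappa_1,\kappa_3+2)$. Then $\kappa_3^2\le2\kappa_1$ and $|\kappa|^2\le n\le|\kappa|^2+2\kappa_3$. Consequently
\[
n+1<|l|^2=|\kappa|^2+4\kappa_3+4\le|\kappa|^2+10\sqrt{\kappa_1}.
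\]
Fix $A\ge Q_0$ with $c_0\sqrt A\ge11$. Let $w=\alpha(t)\sin(x_2)e_1$ be a loop of length $T$ with $\alpha=A$ on $[1,T-1]$. Using fixed cutoffs at both ends, we have $\|w\|_{C^{m+2}}\le A_*$ with $A_*$ independent of $T$ and $n$.

If $k_1=0$, the field $y=e_1\sin(k\cdot x)$ satisfies $w\cdot\nabla y=y\cdot\nabla w=0$. It is therefore an eigenvector of $D$ with eigenvalue $e^{-T|k|^2}$. Take $y_+=e_1\sin(l\cdot x)$ and $\mu=e^{-T|l|^2}$.

Let $X$ consist of the fields $(-\kappa_3,0,\kappa_1)\operatorname{Re}(\zeta(x_2)e^{i\kappa\cdot x})$, and let $y_-$ correspond to $\zeta=1$. These fields have no second component, so \eqref{eq:lin} preserves $X$ and reduces to
\[
\p_t\zeta+i\kappa_1\alpha(t)\sin(x_2)\zeta=\p_2^2\zeta-|\kappa|^2\zeta .
\]
By Lemma~\ref{l:ED}, $\|D|_X\|\le C_0\exp(-T|\kappa|^2-11\sqrt{\kappa_1}(T-2))$. This is less than $\mu$ for large $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:swap}]
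Suppose that $(\W pL_we,\varphi)\ne0$ for all admissible $w$. Every admissible loop can be deformed to zero by scaling its amplitude, and zero loops of different lengths can be deformed into each other. So the sign is constant, and we may assume that it is positive. Define the closed cones
\[
\cC=\overline{\{c\,\W pL_we\}},\qquad\cD=\overline{\{c\,\W pL_w^*\varphi\}},
\]
where $c\ge0$ and $w$ is admissible. They are invariant under all $\W pL_w$ and $\W pL_w^*$ respectively, and
\begin{equation}\label{eq:pos}
(e',\varphi')\ge0\qquad\text{for all }e'\in\cC,\ \varphi'\in\cD .
\end{equation}

Wedge products of distinct Stokes eigenfunctions form an orthogonal basis of $\W pH$. The \emph{level} of such a product is the sum of the $p$ eigenvalues. For $\psi\ne0$, let $[\psi]$ be its nonzero component of lowest level. It belongs to $\W pH_K$ for some $K$, and it is a limit of positive multiples of $\W pe^{t\Delta}\psi$ as $t\to\infty$. Hence both cones are invariant under $\psi\mapsto[\psi]$. Their elements lying in $\W pH_K$ are decomposable, being limits of decomposable vectors of $\W pH_K$. We call a nonzero vector of the smallest possible level a \emph{ground state}.

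\step{Claim 1.} \emph{No nonzero $\psi$ is orthogonal to $\cC$, or to $\cD$.}

Choose $K$ with $[e],[\psi]\in\W pH_K$. As $Y$ runs over $\End(H_K)$, the vector $\W pY[e]$ runs over all decomposable vectors. So the polynomial $Y\mapsto(\W pY[e],[\psi])$ is not identically zero. By Lemma~\ref{l:onto}, $(\W pL_w[e],[\psi])\ne0$ for some admissible $w$. Then $\W p(e^{t\Delta}L_w)[e]\in\cC$ is not orthogonal to $\psi$ for large $t$. The proof for $\cD$ is the same.

\step{Claim 2.} \emph{If $\psi\ne0$ belongs to $\cC$ or to $\cD$, then $[\psi]$ is a ground state.}

By Claim 1, both cones contain ground states. If the claim fails, there are nonzero $e'\in\cC$ and $\varphi'\in\cD$ of two different pure levels. Write $e'=y_1\wedge\dots\wedge y_p$ and $\varphi'=y_1'\wedge\dots\wedge y_p'$, with all factors in some $H_K$. The operator $G$ of Lemma~\ref{l:onto} preserves levels, so
\[
\det\big[(Gy_i,y_j')\big]=(\W pGe',\varphi')=0 .
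\]
The linear map $Y\mapsto[(Yy_i,y_j')]$ is onto the $p\times p$ matrices, and every neighborhood of a singular matrix contains a matrix with negative determinant. So Lemma~\ref{l:onto} gives an admissible $w$ with $(\W pL_we',\varphi')<0$. This contradicts \eqref{eq:pos}.

\step{Case I: $p<12$.}
The ground states are the nonzero vectors of $\W pH_1$. The unit vectors of $\cC\cap\W pH_1$ form a nonempty closed subset of the Grassmannian of oriented $p$-planes in $H_1$. This subset is also open. Indeed, if $e'$ belongs to it, then $\W p(P_1L_wP_1)e'$ is either zero or equal to $[\W pL_we']\in\cC$, and the operators $P_1L_wP_1$ cover a neighborhood of a positive multiple of the identity. The Grassmannian is connected, so $\cC$ contains both $e'$ and $-e'$. By \eqref{eq:pos}, $e'$ is orthogonal to $\cD$, contradicting Claim 1.

\step{Case II: $p\ge12$.}
Let $a_p$ be the $p$-th eigenvalue of $-\Delta$ on $H$, and apply Lemma~\ref{l:kolm} with $n=\max\{a_p-1,1\}$. A basis vector of the smallest level contains all eigenfunctions with eigenvalue at most $n$, and none with eigenvalue above $n+1$. Thus every ground state $\psi$ satisfies $y_-\wedge\psi=0$ and $\iota_{y_+}\psi=0$, where $\iota_y$ is the adjoint of $y\wedge\cdot$. Since $\|y\wedge\psi\|^2+\|\iota_y\psi\|^2=\|y\|^2\|\psi\|^2$, we get $\iota_{y_-}\psi\ne0$ and $y_+\wedge\psi\ne0$. Both of these operations shift levels by a constant. So Claim 2 implies
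\begin{equation}\label{eq:nonzero}
y_+\wedge\psi\ne0\quad\text{and}\quad\iota_{y_-}\psi\ne0\qquad\text{for all nonzero }\psi\in\cC\cup\cD .
\end{equation}

Let $\mu_1\ge\mu_2\ge\dots>0$ be the moduli of the eigenvalues of $D$, counted with algebraic multiplicity. The spectral radius of $\W iD$ is $r_i=\mu_1\cdots\mu_i$. By Claim 1 there is $e'\in\cC$ with a nonzero projection onto the finite-dimensional spectral subspace of $\W pD$ for the eigenvalues of modulus $r_p$. Then $e_s=\W pD^se'$ satisfies $\|e_s\|^{1/s}\to r_p$ as $s\to\infty$, and $e_s/\|e_s\|$ has a limit point $e''\in\cC$. In the same way we obtain $\varphi_s=\W p(D^*)^s\varphi'$ with $\|\varphi_s\|^{1/s}\to r_p$, and a limit point $\varphi''\in\cD$ of $\varphi_s/\|\varphi_s\|$.

If $\mu_{p+1}<\mu$, then
\[
y_+\wedge e_s=\mu^{-s}\W{p+1}D^s(y_+\wedge e')
\]
has growth rate at most $r_{p+1}/\mu<r_p$. Hence $y_+\wedge e''=0$. If $\mu_{p+1}\ge\mu$, then $\mu_p>\|D|_X\|$, and
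\[
\iota_{y_-}\varphi_s=\W{p-1}(D^*)^s\,\iota_{D^sy_-}\varphi'
\]
has growth rate at most $r_{p-1}\|D|_X\|<r_p$. Hence $\iota_{y_-}\varphi''=0$. Either conclusion contradicts \eqref{eq:nonzero}.
\end{proof}

\section{Stabilization: proof of Theorem~\ref{thm:stab}}

We first obtain linear stability.

\begin{lemma}\label{l:linear}
For every loop $u$ and every $\eta>0$ there is a loop $s$ built from $u$, with idle fraction at most $\eta$, such that $\|L_s\|_{H^1\to H^1}\le\frac12$.
\end{lemma}

\begin{proof}
For a loop $s$ of length $T$, let $e^{T\lambda_1}\ge e^{T\lambda_2}\ge\cdots$ be the moduli of the eigenvalues of $L_s$, allowing $\lambda_i=-\infty$. Put $\Sigma_i(s)=\lambda_1+\dots+\lambda_i$, so that $e^{T\Sigma_i}$ is the spectral radius of $\W iL_s$. By compactness $\lambda_i\to-\infty$, so we can fix $N$ with $\Sigma_N(u)<-N$. Define
\[
\Phi(s)=\sum_{i=1}^N\max\{\Sigma_i(s),-N\}\ge-N^2 .
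\]

Suppose that $s$ is built from $u$, with $\Sigma_N(s)<-N$ and $\lambda_1\ge0$. Then $\lambda_N<-1$, so there is a first index $p<N$ with $\lambda_p-\lambda_{p+1}>1/N$. We have $\lambda_i>-1$ for $i\le p$, and hence $\Sigma_p(s)>-N+1$.

Let $e$ and $\varphi$ be the decomposable vectors representing the spectral subspaces of $L_s$ and $L_s^*$ for the $p$ largest eigenvalues, normalized by $(e,\varphi)=1$. The gap gives
\[
\W pL_s^n=(\pm e^{T\Sigma_p})^n(\,\cdot\,,\varphi)\,e+O\big(e^{nT(\Sigma_p-1/N)}\big).
\]
Take the control $w$ from Theorem~\ref{thm:swap}, and set $s_n=s^n*w*s^n$. The product of the two leading terms in $\W p(L_s^nL_wL_s^n)$ vanishes. Since $s_n$ has length $2nT+O(1)$,
\[
\limsup_{n\to\infty}\Sigma_p(s_n)\le\Sigma_p(s)-\frac1{2N}.
\]
For every $i$, the bound $\|\W iL_{s_n}\|\le\|\W iL_s^n\|^2\|\W iL_w\|$ gives $\limsup_n\Sigma_i(s_n)\le\Sigma_i(s)$. So for large $n$ we have $\Sigma_N(s_n)<-N$ and $\Phi(s_n)\le\Phi(s)-\frac1{4N}$. The idle fraction grows by $O(1/n)$.

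Start from $s=u$ and repeat this step, increasing the idle fraction by at most $2^{-i}\eta$ at the $i$-th step. Since $\Phi$ is bounded below, we reach a loop with $\lambda_1<0$. As $L_s$ maps $H$ into $H^1$, a large power of this loop has the required norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Take $s$ from Lemma~\ref{l:linear} with idle fraction at most $\eta/2$. The constants below depend on $s$ and $\nu$ only.

\step{Local attraction.}
Let $\bar u$ be any arrangement of $s$, and let $S(t,t')$ be the propagator of \eqref{eq:lin} along $\bar u$. The interval $[t',t]$ consists of complete copies of $s$, intervals of rest, and at most two incomplete copies. Each complete copy contracts $H^1$ by the factor $\frac12$, and during rest the norm decays at rate $\nu$. Also $\|B(y,y')\|_{H^{-1/2}}\lesssim\|y\|_{H^1}\|y'\|_{H^1}$. Together with parabolic smoothing on unit intervals, this gives $C,\beta>0$, independent of the arrangement, such that
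\[
\|S(t,t')\|_{H^1\to H^1}\le Ce^{-3\beta(t-t')},\qquad
\|S(t,t')\|_{H^{-1/2}\to H^1}\le C(t-t')^{-3/4}e^{-3\beta(t-t')}.
\]
Put $h=f-F_\nu[\bar u]$. If $|h|_*\le\delta$ and $\delta$ is small, the contraction principle solves
\[
y_*(t)=\int_{-\infty}^tS(t,t')\big(h-B(y_*,y_*)\big)(t')\,dt'
\]
in $C_b(\RR;H^1)$, with $\sup_t\|y_*\|_{H^1}\le K|h|_*$. Then $u_*=\bar u+y_*$ is a complete strong solution.

Apply the same principle to the difference from $u_*$, with the weight $e^{2\beta(t-t_1)}$. We obtain $r>0$, independent of small $\delta$, such that any datum within $r$ of $\bar u(t_1)$ in $H^1$ generates a global strong solution $u'$ with
\begin{equation}\label{eq:local}
\|u'(t)-u_*(t)\|_{H^1}\le Ce^{-2\beta(t-t_1)},\qquad t\ge t_1 .
\end{equation}
By weak--strong uniqueness \cite{Tem79}, $u'$ coincides with every Leray--Hopf solution that has this datum and satisfies the energy inequality from $t_1$.

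\step{Global attraction.}
Assume $\delta\le1$, and let $R_0^2=1+\nu^{-2}(1+\sup_t\|F_\nu[s]\|)^2$. The energy inequality gives
\[
\|u'(t)\|^2\le e^{-\nu(t-t_0)}\|u'(t_0)\|^2+\nu^{-2}\sup_t\|f\|^2_{H^{-1}}
\]
for any Leray--Hopf solution $u'$. So $\|u'(t)\|\le R_0$ after a time that depends only on $\|u'(t_0)\|$. On any later interval of length $T_0$ on which $\bar u=0$, we have $\|f\|_{H^{-1}}\le\delta$. The energy inequality then bounds the mean value of $\|\nabla u'\|^2$ over this interval by
\[
\frac{R_0^2}{\nu T_0}+\frac{\delta^2}{\nu^2}.
\]
Fix $T_0\ge2$ large and $\delta$ small so that this is less than $r^2$. The interval then contains a time $t_1$ from which \eqref{eq:local} applies.

Finally, let $\tilde u=s^n*0*s^n$, where the zero loop has length $T_0$. For large $n$, the idle fraction of $\tilde u$ is at most $\eta$. Every arrangement of $\tilde u$ is an arrangement of $s$. If $\tilde u$ has length $P$, such an arrangement has a rest interval of length $T_0$ inside every interval of length $2P+T_0$. So $t_1-t_0$ is bounded in terms of $\|u'(t_0)\|$, and \eqref{eq:local} gives the estimate in Definition~\ref{def:attract}.
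\end{proof}

\section{Viscous and inviscid flows with nearly the same force}

The first lemma lets an Euler flow imitate the effect of a small force $g$. The force that is actually applied is close to $g$ in the weak norm $|\cdot|_*$, while the change in velocity is a pure oscillation.

\begin{lemma}\label{l:mikado}
Let $v$ be a smooth $H$-valued field on a compact time interval $I$, and let $I'$ be a compact interval in the interior of $I$. Let $4\le p<\infty$ and $\eta>0$. There is $\delta>0$ with the following property. If $g$ is smooth, $H$-valued, and supported in $I'$, with $\|g\|_{C^1(I;L^p)}\le\delta$, then for every $d>0$ there is a loop $z$ on $I$ such that
\[
\|z\|_{L^\infty}+\|F_0[v+z]-F_0[v]\|_{L^\infty L^p}\le\eta,\qquad|F_0[v+z]-F_0[v]-g|_*\le d .
\]
If $v=0$, then $\delta$ depends only on $p$, $\eta$, and a lower bound for the distance from $I'$ to $\p I$.
\end{lemma}

\begin{proof}
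By \cite[Lemma 2.3]{DS17}, for each compact set $\mathcal N$ of positive definite matrices there is a smooth $W:\mathcal N\times\TT^3\to\RR^3$ with
\[
\Div_\xi W=0,\qquad\Div_\xi(W\otimes W)=0,\qquad\int W\,d\xi=0,\qquad\int W(M,\xi)\otimes W(M,\xi)\,d\xi=M .
\]
Write $W=\curl_\xi A$ with $A$ smooth. Let $\Psi$ solve $(\p_t+v\cdot\nabla)\Psi=0$, with $\Psi=x$ at the left endpoint of $I$. Let $\chi$ be a cutoff in time, supported inside $I$ and equal to $1$ on $I'$.

The symmetric tensor $R=\nabla\Delta^{-1}g+(\nabla\Delta^{-1}g)^T$ satisfies $\Div R=g$ and $\|R\|_{C^1(I;W^{1,p})}\lesssim\delta$. In particular $|R|\lesssim\delta$. Take $0<\rho<1$ and $\delta=c\rho^2$, with $c$ so small that $|R|\le\rho^2/2$. Then
\[
M=\nabla\Psi(\mathrm{Id}+\rho^{-2}R)\nabla\Psi^T
\]
stays in a compact set $\mathcal N$ that depends only on $v$. For a large integer $\lambda$, set
\[
z=\lambda^{-1}\curl\big[\rho\chi\nabla\Psi^TA(M,\lambda\Psi)\big]=(Z+\lambda^{-1}Z_1)(x,t,\lambda\Psi),\qquad Z=\rho\chi\nabla\Psi^{-1}W(M,\xi).
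\]
Here we used $\det\nabla\Psi=1$, and $Z_1$ collects the derivatives that do not fall on the phase $\lambda\Psi$. With constants depending on $v$ and $\chi$,
\[
|Z|+|\nabla_\xi Z|\lesssim\rho,\qquad|\nabla_{x,t}Z|+|Z_1|+|\nabla_\xi Z_1|\lesssim\rho+\rho^{-1}|\nabla_{x,t}R| .
\]

We have $F_0[v+z]-F_0[v]=\PP\big(\p_tz+v\cdot\nabla z+z\cdot\nabla v+\Div(z\otimes z)\big)$. The terms of order $\lambda$ vanish, because $\Psi$ is transported by $v$ and $W\cdot\nabla_\xi W=0$. So the expression in parentheses equals $Y(x,t,\lambda\Psi)+O(\lambda^{-1})$, where
\[
Y=(\p_t+v\cdot\nabla_x)Z+Z\cdot\nabla v+\Div_x(Z\otimes Z)+(\nabla\Psi^T\nabla_\xi)\cdot(Z\otimes Z_1+Z_1\otimes Z).
\]
Thus $|Y|\lesssim\rho+\rho^{-1}|\nabla_{x,t}R|$, and its $L^p$ norm is $O(\rho+\delta/\rho)=O(\rho)$. This gives the first estimate for small $\rho$ and large $\lambda$.

The mean of $Y$ in $\xi$ is $\Div\big(\chi^2(\rho^2\mathrm{Id}+R)\big)=g$. By nonstationary phase, $Y(x,t,\lambda\Psi)\to g$ in $H^{-1}$ as $\lambda\to\infty$, uniformly in $t$. The sequence is bounded in $L^2$, so it also converges in $H^{-1/2}$. If $v=0$, then $\Psi=x$, and the constants depend only on $p$ and $\|\chi'\|_{L^\infty}$.
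\end{proof}

For $k\in\ZZ^2\times\{0\}$ with $k\ne0$, let $k^\perp=(-k_2,k_1,0)$ and $\Theta_k=\sqrt2\sin(k\cdot x)e_3$. This is a steady Euler flow with $\|\Theta_k\|=1$. The objects of our induction are Euler flows that reach $\Theta_k$, discard it, and start again from rest.

\begin{definition}
Let $0<\tau\le1$. A \emph{$\tau$-cycle} of length $P$ is an $H$-valued field $v$ on $[0,P]$ that vanishes near both endpoints and is smooth except at \emph{jump times} $t_1,\dots,t_J$, where $1\le J\le P$. The \emph{jump intervals} $[t_i-\tau,t_i+\tau]$ are disjoint and lie in $(0,P)$, and for some $k$ with $|k|\ge\tau^{-3}$,
\[
v=\Theta_k\ \text{ on }[t_i-\tau,t_i),\qquad v=0\ \text{ on }[t_i,t_i+\tau].
\]
The force $F_0[v]$ is computed away from the jump times. It vanishes on the jump intervals, so it is smooth. We set
\[
\mathcal E(v)=\frac1P\int_0^P\|v\|^2dt,\qquad\mathcal R(v)=\frac J{2P}.
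\]
\end{definition}

Thus $\mathcal R(v)$ is the mean rate at which energy is discarded. From now on $C$ denotes absolute constants.

\begin{lemma}\label{l:cycle}
Let $v$ be a $\tau$-cycle of length $P$, let $4\le p<\infty$, and let $0<d\le\tau$. There are $0<\nu<d$ and a loop $u$ of length $P$ such that
\begin{equation}\label{eq:c1}
\|F_\nu[u]-F_0[v]\|_{L^\infty L^p}\le C\tau,\qquad|F_\nu[u]-F_0[v]|_*\le d,\qquad\Big|\frac\nu P\int_0^P\|\nabla u\|^2dt-\mathcal R(v)\Big|\le\tau .
\end{equation}
Moreover, for every $d'>0$ there is a $(\tau/8)$-cycle $v'$, with the same length and jump times as $v$, such that
\begin{equation}\label{eq:c2}
\|F_0[v']-F_\nu[u]\|_{L^\infty L^p}\le C\tau,\qquad|F_0[v']-F_\nu[u]|_*\le d' .
\end{equation}
On the jump intervals of $v$ we have $\|u\|,\|v'\|\le1+C\tau$. Outside them, $u=v$ and $\|v'-v\|\le\tau$.
\end{lemma}

\begin{proof}
We make the same changes near each jump, and we place the jump at $t=0$. The parameters are chosen in the following order: $Q$ large, $\iota$ small, $M_1$ large, $M$ large. The constants may depend on $\tau$ where indicated.

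\step{Raising the frequency.}
Let $S$ be smooth, odd, and $2\pi$-periodic, with $|S|\le\pi$ and $S(s)=s$ for $|s|\le\pi-\iota$. Put $q_1=M_1k^\perp$ and $k'=k-q_1$. Let $\chi_1$ rise from $0$ to $1$ inside $(-\tau,-3\tau/4)$, with $|\chi_1^{(i)}|\le C\tau^{-i}$ for $i=1,2$. On this interval replace $v$ by
\[
\chi_1'(t)\frac k{|k|^2}S(q_1\cdot x)+\sqrt2\sin\big(k\cdot x-\chi_1(t)S(q_1\cdot x)\big)e_3 .
\]
The first term is a shear that transports the second. So the Euler force is $\chi_1''|k|^{-2}kS(q_1\cdot x)$. It is bounded by $C\tau^{-2}|k|^{-1}\le C\tau$, and it tends to zero in $H^{-1/2}$ as $M_1\to\infty$.

The final state is directed along $e_3$ and equals $\Theta_{k'}$ outside a set of measure $\iota/\pi$. Inside $(-3\tau/4,-\tau/2)$, pass from it to $\Theta_{k'}$ by a smooth convex combination, and keep $\Theta_{k'}$ until $t=0$. This needs a force of size $C\iota^{1/p}/\tau$ in $L^p$. Call the resulting field $v_1$. Its norm on the jump interval is at most $1+C\tau$. For large $M_1$ we have $|k'|\ge(\tau/8)^{-3}$, and $Q/|k'|$ is as small as we wish.

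\step{One force with two different effects.}
Put
\[
q=Mk'^\perp,\qquad\nu=|q|^{-2},\qquad b=Q\frac{k'}{|k'|^2}\sin(q\cdot x),
\]
so that $\nu\Delta b=-b$. Choose $\beta\in C_c^\infty(-3\tau/8,-\tau/8)$, depending only on $\tau$, that equals $1$ on an interval of length $\tau/16$ and satisfies $\int\beta\,dt=\int t\beta\,dt=0$. Then
\[
\beta_1=\beta+\int_{-\infty}^t\beta\qquad\text{and}\qquad\beta_2=\int_{-\infty}^t\beta_1
\]
are supported in the same interval. We apply the force $(\beta'+\beta)b$, whose size is $O_\tau(Q/|k'|)$.

For the Euler equations, the response on $[-3\tau/8,-\tau/8]$ is
\[
\beta_1b+\sqrt2\sin\big(k'\cdot x-Q\beta_2\sin(q\cdot x)\big)e_3 .
\]
It returns exactly to $\Theta_{k'}$. Inserting it into $v_1$ gives a $(\tau/8)$-cycle $v_2$.

For the viscous equations, let $u=v_1$ outside $[-\tau/2,\tau]$, and on this interval let
\[
u=\beta b+\chi_2(t)\,\theta\,e_3 .
\]
Here $\chi_2$ falls from $1$ to $0$ inside $(\tau/4,3\tau/8)$. For $t\le-3\tau/8$ we take $\theta=\sqrt2e^{-\nu|k'|^2\omega(t)}\sin(k'\cdot x)$, where $\omega$ is smooth and nondecreasing, $\omega=0$ for $t\le-\tau/2$, and $\omega'=1$ for $t\ge-7\tau/16$. For $t\ge-7\tau/16$ we let $\theta$ solve
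\[
\p_t\theta+\beta b\cdot\nabla\theta=\nu\Delta\theta .
\]
These two prescriptions agree where they overlap, and $u$ is a loop.

We have $\theta=\sqrt2\operatorname{Im}(e^{ik'\cdot x}\zeta(q\cdot x,t))$ and $\|\theta\|_{L^2}=\|\zeta\|_{L^2}$, where
\[
\p_t\zeta+iQ\beta(t)\sin(s)\zeta=\p_s^2\zeta-\nu|k'|^2\zeta .
\]
Lemma~\ref{l:ED} and the maximum principle give
\begin{equation}\label{eq:dead}
\|\theta(t)\|_{L^2}\le C_0e^{-c_0\sqrt Q\,\tau/16},\qquad|\theta|\le\sqrt2,\qquad t\ge-\tau/8 .
\end{equation}
So the viscous flow loses almost all the energy of $\Theta_{k'}$, and the inviscid flow loses none of it.

\step{Estimates for the viscous flow.}
By construction,
\[
F_\nu[u]=F_0[v_2]+g_1+g_2,\qquad g_2=\chi_2'\theta e_3 .
\]
The term $g_1$ equals $-\nu\Delta v_1$ outside $[-\tau/2,\tau]$, equals $\nu|k'|^2(1-\omega')\theta e_3$ on $[-\tau/2,-7\tau/16]$, and vanishes on $[-7\tau/16,\tau]$. Hence $\|g_1\|_{C^1L^p}\to0$ as $M\to\infty$.

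For $t\ge0$, the function $\theta$ solves the heat equation. Analyticity of the heat semigroup gives $\|\p_t\theta(t)\|_{L^p}\lesssim_pt^{-1}\|\theta(0)\|_{L^p}$, uniformly in $\nu$. By \eqref{eq:dead} and interpolation, $\|g_2\|_{C^1L^p}\to0$ as $Q\to\infty$, uniformly in the later parameters. This proves the first two bounds in \eqref{eq:c1}.

By the energy equality for $\theta$ and \eqref{eq:dead}, the contribution of $\chi_2\theta$ to $\nu\int\|\nabla u\|^2dt$ is arbitrarily close to $\frac12$ at each jump. The shear $\beta b$ contributes $O_\tau(Q^2/|k'|^2)$, and the remaining contribution tends to zero as $M\to\infty$. Since $J\le P$, the last bound in \eqref{eq:c1} follows.

\step{Restoring the Euler flow.}
We apply Lemma~\ref{l:mikado} with $\eta=\tau$ on time intervals with disjoint interiors.

For $g_2$, use $I=[\tau/8,\tau/2]$ and $I'=[\tau/4,3\tau/8]$. Here $v_2=0$, so the required smallness depends only on $\tau$ and $p$. It is ensured by the choice of $Q$.

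For $g_1$, use the components of $[0,P]\setminus\bigcup_i(t_i-3\tau/8,\,t_i+\tau/2)$. On them $v_2=v_1$ is smooth and independent of $M$, and $g_1$ is supported in fixed compact subintervals of their interiors. So the required smallness is ensured by the choice of $M$.

Let $v'$ be $v_2$ plus the resulting loops $z$, taken with weak error at most $d'$. They vanish on $[-\tau/8,\tau/8]$, so $v'$ is a $(\tau/8)$-cycle. It satisfies \eqref{eq:c2} and the stated bounds on its norm.
\end{proof}

\section{Dissipation anomaly for all solutions: proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use controls with $m=1$. Put $\tau_j=8^{1-j}$, $p_j=j+3$, and $d_1=1$. Let $v_1$ be the $1$-cycle of length $P_1=5$ that equals $\chi(t)\Theta_{e_1}$ for $t<3$ and vanishes for $t\ge3$, where $\chi$ rises from $0$ to $1$ inside $(1,2)$.

\step{The induction.}
Suppose that a $\tau_j$-cycle $v_j$ of length $P_j$ and a number $d_j>0$ are given. Apply Lemma~\ref{l:cycle} with $p=p_j$ and a small $d\le\min\{d_j,\tau_j\}$. We obtain a viscosity $\nu_j<d$ and a loop $u_j$. We take $d$ so small that the force of every control is at most $\min\{d_j,\tau_j\}$ in $C^1$ and satisfies the hypothesis of Lemma~\ref{l:mikado} with $v=0$, $p=p_j$, and $\eta=\tau_j$. This is possible because controls vanish within time $1$ of their endpoints.

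Apply Theorem~\ref{thm:stab} to $u_j$ with $\nu=\nu_j$ and $\eta=\tau_j/4$. We obtain a loop $\tilde u_j$ of some length $P_{j+1}\ge2P_j$, and constants $\delta_j,K_j$. Only now do we choose
\[
d_{j+1}=\min\Big\{\frac{d_j}2,\ \frac{\delta_j}{10},\ \frac{\tau_j}{5K_j}\Big\}.
\]
In $\tilde u_j$, replace each copy of $u_j$ by the cycle $v'$ of Lemma~\ref{l:cycle} with $d'=d_{j+1}$. Replace each control $w$ by the loop $z$ of Lemma~\ref{l:mikado} with $g=F_{\nu_j}[w]$ and weak error at most $d_{j+1}$. The result is a $\tau_{j+1}$-cycle $v_{j+1}$ of length $P_{j+1}$, and
\begin{equation}\label{eq:next}
\|F_0[v_{j+1}]-F_{\nu_j}[\tilde u_j]\|_{L^\infty L^{p_j}}\le C\tau_j,\qquad|F_0[v_{j+1}]-F_{\nu_j}[\tilde u_j]|_*\le d_{j+1}.
\end{equation}

At each stage $\max\{1,\sup_t\|v_j\|\}$ grows by at most $C\tau_j$. So all the $v_j$ and $\tilde u_j$ are bounded in $H$ by an absolute constant. The jump intervals and the controls occupy a fraction $O(\tau_j)$ of the time, and hence
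\[
|\mathcal E(v_{j+1})-\mathcal E(v_j)|\le C\tau_j,\qquad(1-\tau_j/4)\mathcal R(v_j)\le\mathcal R(v_{j+1})\le\mathcal R(v_j).
\]
Therefore there are numbers $U_0\ge0$ and $\epsilon_0\ge\frac1{10}\prod_j(1-\tau_j/4)>0$ such that
\begin{equation}\label{eq:limits}
\mathcal E(v_j)=U_0^2+O(\tau_j),\qquad\mathcal R(v_j)=\epsilon_0+O(\tau_j).
\end{equation}

\step{The force.}
We define families $\cJ_j$ of non-overlapping intervals of length $P_j$. The family $\cJ_j$ contains $[-P_j,0]$ and $[0,P_j]$. In addition, when $\tilde u_j$ is placed on an interval of $\cJ_{j+1}$, the subintervals occupied by copies of $u_j$ belong to $\cJ_j$. We take the smallest families obeying these rules. They are consistent, and $\bigcup\cJ_j\subset\bigcup\cJ_{j+1}$, because $\tilde u_j$ begins and ends with $u_j$.

Let $f_j$ be the translate of $F_0[v_j]$ on each interval of $\cJ_j$, and zero elsewhere. By \eqref{eq:c1}, \eqref{eq:next}, and the bound on the forces of controls,
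\[
\|f_{j+1}-f_j\|_{L^\infty(\RR;L^{p_j})}\le C\tau_j,\qquad|f_{j+1}-f_j|_*\le2d_j .
\]
So $f_j$ converges to some $f$, uniformly on $\RR$, in every $L^p$ with $p<\infty$. Each $f_j$ is Lipschitz in time and has compact range. This proves (1).

\step{Attraction.}
Let $\bar u_j$ be the arrangement of $\tilde u_j$ on the intervals of $\cJ_{j+1}$. By \eqref{eq:next},
\[
|f-F_{\nu_j}[\bar u_j]|_*\le d_{j+1}+\sum_{i>j}2d_i\le5d_{j+1}\le\min\{\delta_j/2,\ \tau_j/K_j\}.
\]
Theorem~\ref{thm:stab} gives a solution $u^{\nu_j}$ with force $f$ that attracts all solutions and satisfies
\begin{equation}\label{eq:close}
\sup_t\|u^{\nu_j}-\bar u_j\|_{H^1}\le\tau_j .
\end{equation}
This proves (2).

\step{Long time averages.}
Every point of $[0,T]$ outside $\bigcup\cJ_j$ lies in a control of some stage $i\ge j$. Each interval of $\cJ_{i+1}$ meets $[0,T]$ in an initial segment or in a null set. By the definition of the idle fraction, these points therefore have total measure at most $\sum_{i\ge j}\tau_iT/4\le\tau_jT/2$. At such times $\|\bar u_j\|_{H^1}\le C\nu_j\le C\tau_j$. On the intervals of $\cJ_j$, the field $\bar u_j$ is a copy of $u_j$.

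By Lemma~\ref{l:cycle} and \eqref{eq:limits}, all limit points as $T\to\infty$ of
\[
\frac1T\int_0^T\|\bar u_j\|^2dt\qquad\text{and}\qquad\frac{\nu_j}T\int_0^T\|\nabla\bar u_j\|^2dt
\]
are within $C\tau_j$ of $U_0^2$ and $\epsilon_0$ respectively. By \eqref{eq:close} and the triangle inequality, the same holds for $u^{\nu_j}$. By exponential attraction in $H^1$, it holds for every Leray--Hopf solution. This is (3). Finally, $\epsilon=\langle(f,u)\rangle\le U\sup_t\|f\|$ implies $U_0>0$.

The statement in Remark~\ref{rem:periodic} follows by taking the periodic extension of $\tilde u_j$ together with its own force. That force is within $C\tau_j$ of $f$ in $L^{p_j}$ on $[-P_{j+1},P_{j+1}]$.
\end{proof}

\begin{thebibliography}{BCCDS24}

\bibitem[ABN22]{ABN22} D. Albritton, R. Beekie, and M. Novack. Enhanced dissipation and H\"ormander's hypoellipticity. \emph{J. Funct. Anal.}, 283:109522, 2022. arXiv:2105.12308.

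\bibitem[AS05]{AS05} A. Agrachev and A. Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.}, 7:108--152, 2005.

\bibitem[BC08]{BC08} M. Bessa and M. Carvalho. On the spectrum of infinite dimensional random products of compact operators. \emph{Stoch. Dyn.}, 8, 2008. arXiv:0709.3496.

\bibitem[BCCDS24]{BCCDS} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, and M. Sorella. Onsager critical solutions of the forced Navier--Stokes equations. \emph{Commun. Pure Appl. Anal.}, 23, 2024. arXiv:2212.08413.

\bibitem[BCZ17]{BCZ17} J. Bedrossian and M. Coti Zelati. Enhanced dissipation, hypoellipticity, and anomalous small noise inviscid limits in shear flows. \emph{Arch. Ration. Mech. Anal.}, 224:1161--1204, 2017.

\bibitem[BDL23]{BDL23} E. Bru\`e and C. De Lellis. Anomalous dissipation for the forced 3D Navier--Stokes equations. \emph{Comm. Math. Phys.}, 400:1507--1533, 2023.

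\bibitem[BM15]{BM15} J. Bochi and I. D. Morris. Continuity properties of the lower spectral radius. \emph{Proc. Lond. Math. Soc.}, 110:477--509, 2015.

\bibitem[BRS11]{BRS11} V. Barbu, S. S. Rodrigues, and A. Shirikyan. Internal exponential stabilization to a nonstationary solution for 3D Navier--Stokes equations. \emph{SIAM J. Control Optim.}, 49:1454--1478, 2011.

\bibitem[BV05]{BV05} J. Bochi and M. Viana. The Lyapunov exponents of generic volume-preserving and symplectic maps. \emph{Ann. of Math.}, 161:1423--1485, 2005.

\bibitem[CF09]{CF09} A. Cheskidov and S. Friedlander. The vanishing viscosity limit for a dyadic model. \emph{Phys. D}, 238:783--787, 2009.

\bibitem[Che23]{Che23} A. Cheskidov. Dissipation anomaly and anomalous dissipation in incompressible fluid flows. arXiv:2311.04182.

\bibitem[CK15]{CK15} A. Cheskidov and L. Kavlie. Pullback attractors for generalized evolutionary systems. \emph{Discrete Contin. Dyn. Syst. Ser. B}, 20:749--779, 2015.

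\bibitem[CMTZ16]{CMTZ} J. Cyranka, P. B. Mucha, E. S. Titi, and P. Zgliczy\'nski. Stabilizing the long-time behavior of the Navier--Stokes equations and damped Euler systems by fast oscillating forces. arXiv:1601.04612.

\bibitem[Cor07]{Cor07} J.-M. Coron. \emph{Control and Nonlinearity}. Amer. Math. Soc., 2007.

\bibitem[CP25]{CP25} A. Cheskidov and Q. Peng. Anomalous dissipation at Onsager-critical regularity. arXiv:2512.24568.

\bibitem[DF02]{DF02} C. R. Doering and C. Foias. Energy dissipation in body-forced turbulence. \emph{J. Fluid Mech.}, 467:289--306, 2002.

\bibitem[DS17]{DS17} S. Daneri and L. Sz\'ekelyhidi, Jr. Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.}, 224:471--514, 2017.

\bibitem[JS24]{JS24} C. J. P. Johansson and M. Sorella. Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field. Preprint, 2024.

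\bibitem[Kol41]{Kol41} A. N. Kolmogorov. The local structure of turbulence in incompressible viscous fluid for very large Reynolds numbers. \emph{Dokl. Akad. Nauk SSSR}, 30:301, 1941.

\bibitem[Li26]{Li26} C. Li. Stability of anomalous dissipation for the forced three-dimensional Navier--Stokes equations under geometric perturbations. arXiv:2605.18126.

\bibitem[Row25]{Row25} K. Rowan. Superexponential dissipation enhancement on $\TT^d$. Preprint, 2025.

\bibitem[Shn97]{Shn97} A. Shnirelman. On the nonuniqueness of weak solution of the Euler equation. \emph{Comm. Pure Appl. Math.}, 50:1261--1286, 1997.

\bibitem[Tem79]{Tem79} R. Temam. \emph{Navier--Stokes Equations: Theory and Numerical Analysis}. North-Holland, 1979.

\bibitem[Wei21]{Wei21} D. Wei. Diffusion and mixing in fluid flow via the resolvent estimate. \emph{Sci. China Math.}, 64:507--518, 2021.

\end{thebibliography}

\end{document}
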